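\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
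\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\diag}{\mathrm{diag}}

\title{Fields of definition of Heegner points\\ on covers of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to Shimura's reciprocity law for Shimura curves over any totally real field. It takes the form of a Hilbert irreducibility theorem with finitely many exceptions: on any finite cover, the degree of a Heegner point over the class fields of complex multiplication equals the degree of the cover over its congruence part. In particular, Heegner points detect the congruence subgroups of a cocompact arithmetic Fuchsian group. The proof compares Heegner points of different discriminants through their supersingular specializations, and uses the recent zero-free half-plane for Dedekind zeta functions. We also obtain an open image theorem at Heegner points for arbitrary $\ell$-adic families, and a uniform bound for the divisibility of Heegner points on an elliptic curve.
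\end{abstract}

\section{Introduction}

Let $F$ be a totally real field and let $B$ be a quaternion algebra over $F$ which splits at exactly one real place. Let $X$ be a connected component of the Shimura curve of a maximal order of $B$. For $F=\Q$ this is the curve $X_0^D(1)$, where $D$ is the discriminant of $B$.

By a theorem of Shimura \cite{Shi}, a Heegner point on a congruence cover of $X$ is defined over an abelian extension of its CM field. When $B$ is a division algebra there are no cusps, and this theorem is the main source of points with known arithmetic. Molina \cite{Mol1}, for instance, finds equations of hyperelliptic Shimura curves from the fields of definition and the specializations of their Weierstrass points, all of which are Heegner points. It is natural to ask which other curves above $X$ have a theory of complex multiplication. A related problem is to recognize congruence subgroups by arithmetic means. Calegari, Dimitrov and Tang \cite{CDT} did this for $\SL_2(\Z)$ using Fourier expansions, which do not exist in the compact case.

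For covers of tori, with torsion points in place of Heegner points, the corresponding question was answered by Dvornicich and Zannier \cite{DZ} and Zannier \cite{Zan}. The method of \cite{Zan} combines Chebotarev's theorem over finite fields with the group law. The first ingredient survives on a Shimura curve, but it only produces \emph{some} Heegner points with irreducible fibre.

Ihara \cite{Iha} showed that a principal modular curve in characteristic $p$ has no non-trivial unramified cover in which all supersingular points split completely. Cornut \cite{Cor} combined this with the surjectivity of specialization to study Heegner points along a tower of conductors. Surjectivity and equidistribution of specializations were further studied in \cite{CV,Mic,JK}, and at the primes of bad reduction in \cite{Mol2}. Ihara's theorem does not apply to ramified covers, it controls only the normal subgroup generated by Frobenius elements, and it rests on the congruence subgroup property of $\SL_2(\Z[1/p])$.

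The aim of this paper is to answer the question for every $B$ and every cover. Let $F^{(2)}$ be the compositum of all quadratic extensions of $F$. For a number field $k$, let $\Omega_k$ be the maximal abelian extension of $kF^{(2)}$. It contains all abelian extensions of all the CM fields involved. Let $C\to X$ be a finite cover over $\Qb$, with arbitrary ramification, and let $C^{\rm cong}$ be the largest congruence cover through which it factors. We prove that, for $k$ large enough,
\begin{equation}\label{eqintro}
[\Omega_k(P):\Omega_k]=\deg(C\to C^{\rm cong})
\end{equation}
for \emph{all but finitely many} points $P\in C$ above Heegner points (Theorem \ref{main}). Thus a cover with infinitely many Heegner points over $\Omega_k$ is a congruence cover.

There are two applications. In any $\ell$-adic family on a Shimura curve, the non-congruence part of the monodromy survives at all but finitely many Heegner points (Theorem \ref{open}). For a modular or Shimura parametrization $\psi$ of an elliptic curve $A/\Q$ without CM, there is a single integer $m_0$ such that, for all but finitely many Heegner points $y$, the relation $\psi(y)\in mA(\Omega_k)$ forces $m\mid m_0$ (Theorem \ref{div}).

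The proof has two halves. We first construct one auxiliary Heegner point $y_0$ whose fibre has full Galois group and is independent of the complex conjugate fibre. As $\fp$ runs over the primes inert in the CM field of $y_0$, the Frobenius element of the supersingular point $y_0\bmod\fp$ then takes every value. Given any Heegner point $y$ of large discriminant, we choose such a prime which is small and is also inert in the CM field of $y$. Some conjugate of $y$ has the same specialization as $y_0$, and inherits its Frobenius element.

The small prime is supplied by the zero-free half-plane for Dedekind zeta functions, obtained in the recent preprints \cite{CT,Liu} following \cite{OAI}. This input is used only in Lemma \ref{prime}. The finite exceptional sets are not made effective here.

In \S\ref{secSh} we fix notation and state the main theorem. In \S\ref{secHecke} we show that suitable Hecke translates of a cover are independent. The auxiliary point is constructed in \S\ref{secOrd}. Supersingular specialization is treated in \S\ref{secSS}, and the proof is completed in \S\ref{secProof}. The applications occupy \S\ref{secFam} and \S\ref{secDiv}.

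\section{Covers of Shimura curves}\label{secSh}

We regard $\Qb$ as a subfield of $\C$, and $F$ as a subfield of $\R$ through the place where $B$ splits. Write $c$ for complex conjugation and $\cG_M=\Gal(\Qb/M)$. Hats denote finite ad\`eles. Fix a maximal order $\cO\subset B$, and identify $\cO_v$ with $M_2(\cO_{F,v})$ at each finite place where $B$ splits.

For an integer $n\geq1$, let $U_n$ be the kernel of $\widehat\cO^\times\to(\cO/n\cO)^\times$. Let $\Sh_n/F$ be the canonical model of
\[
B^\times\backslash(\C\setminus\R)\times\widehat B^\times/U_n,
\]
with the cusps added if $B=M_2(\Q)$. Let $X_n$ be the component containing $\cH\times\{1\}$, where $\cH$ is the upper half plane, and put $X=X_1$. The curve $X_n$ is defined over the narrow ray class field $F_n$ of conductor $n$.

A \emph{Heegner point} is a point $y=[z,g]$ such that $z$ is fixed by $K^\times$ for a CM extension $K\subset B$ of $F$. Let $\ff\subset\cO_F$ be the conductor of the order $K\cap g\widehat\cO g^{-1}$, and put
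\[
\Delta(y)=\N_{F/\Q}(\mathfrak d_{K/F}\,\ff^2).
\]
Only finitely many Heegner points of $X_n$ have $\Delta(y)$ below a given bound. Shimura's reciprocity law states that $y$ is defined over $K^{\rm ab}$ and that, with the Artin map suitably normalized,
\begin{equation}\label{rec}
\rec(t)[z,g]=[z,tg],\qquad t\in\widehat K^\times.
\end{equation}
Hence the conductor of $K(y)/K$ divides $n\ff$.

Put $\cF=\bigcup_n\Qb(X_n)$. It is a Galois extension of $\Qb(X)$, and we fix an algebraic closure $\overline\cF$. A \emph{cover} of $X$ is a smooth connected projective curve $C/\Qb$ with a finite map to $X$. It is a \emph{congruence cover} if $\Qb(C)\subset\cF$. In general $C^{\rm cong}$ is the curve with function field $\Qb(C)\cap\cF$. A point $P$ of $C$ is called a Heegner point if its image $y$ in $X$ is one, and then $\Delta(P)=\Delta(y)$.

\begin{theorem}\label{main}
There is $\delta>0$, depending only on $F$, with the following property. Every cover $C\to X$ has a model over a number field $k_0$ such that, for each number field $k\supset k_0$, all but finitely many Heegner points $P$ of $C$ satisfy
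\[
[k'\Omega_k(P):k'\Omega_k]=\deg(C\to C^{\rm cong})
\]
for every Galois extension $k'/F$ of degree at most $\Delta(P)^\delta$.
\end{theorem}

Taking $k'=F$ gives \eqref{eqintro}. For the covers defined by subgroups we obtain at once:

\begin{corollary}
Let $\Gamma$ be a subgroup of finite index of the Fuchsian group attached to $\cO$. Then $\Gamma$ is a congruence subgroup if and only if infinitely many Heegner points of $\Gamma\backslash\cH$ are defined over $\Omega_k$ for some number field $k$.
\end{corollary}

We shall work with a Galois version of the theorem.

\begin{definition}
Let $G$ be a finite group. A \emph{$G$-cover} $(Y,n,k)$ consists of an integer $n\geq3$, a Galois cover $Y\to X_n$ with group $G$ such that $\Qb(Y)\cap\cF=\Qb(X_n)$, and a finite Galois extension $k/F$, containing $F_n$, over which the cover and the action of $G$ are defined.
\end{definition}

If $y\in X_n(\Qb)$ is not a branch point, the Galois action on its fibre gives a homomorphism $\rho_y:\cG_{k(y)}\to G$, defined up to conjugation.

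\begin{theorem}\label{galois}
There is $\delta=\delta(F)>0$ such that, for any $G$-cover $(Y,n,k)$, all but finitely many Heegner points $y$ of $X_n$ satisfy $\rho_y(\cG_{k'\Omega_k})=G$ for every Galois extension $k'/F$ of degree at most $\Delta(y)^\delta$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{galois} implies Theorem \ref{main}]
The Galois closure of $\cF\,\Qb(C)$ over $\cF$ descends to a $G$-cover $(Y,n,k_0)$ with $\Qb(C)\subset\Qb(Y)$. Let $C'$ be the curve with function field $\Qb(X_n)\Qb(C)$. Its degree over $X_n$ is $d=[\cF\,\Qb(C):\cF]=\deg(C\to C^{\rm cong})$. Enlarge $k_0$ so that all these curves and maps are defined over it.

Let $P'\in C'$ lie above $P$, and let $y$ be its image in $X_n$. The point $y$ is rational over $\Omega_k$, and $C'\to X_n\times C$ is birational onto its image. So, with finitely many exceptions, $P$ and $P'$ have the same degree over $k'\Omega_k$. This degree is at most $d$. It is at least $d$ by Theorem \ref{galois}, applied with the Galois closure of $k$.
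\end{proof}

We shall use several times Jordan's lemma: a subgroup of a finite group which meets every conjugacy class is the whole group.

\section{Hecke translates of a cover}\label{secHecke}

Let $B^1$ and $\bG$ be the groups of elements of reduced norm one in $B$ and $\widehat B$. By strong approximation, right translation by $\bG$ preserves the identity component of the tower $(\Sh_n)$. Hence $\bG$ acts on $\cF$ by $(gf)(x)=f(xg)$. Extending automorphisms to $\overline\cF$, we get an action of $\bG$ on the set of finite Galois extensions of $\cF$. Each such extension descends to some $X_n$, so its stabilizer is open.

Write $\bG=\bG_D\times\bG^D$, where $\bG_D$ is the compact factor at the finite places ramified in $B$. We need two facts about $B^1$.
\begin{itemize}
\item[(a)] The profinite completion of $B^1$ is $\bG_D$. This follows from Margulis' description of its normal subgroups \cite{Mar}.
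\item[(b)] A topological central extension of $\bG$ by $\R/\Z$ which splits over $B^1$ is trivial. This is the vanishing of the metaplectic kernel \cite[Main Theorem]{PR}, which applies because $\SL_2(\R)$ is not simply connected.
\end{itemize}
Serre's congruence subgroup theorem plays a similar role in the study of Hecke operators on non-congruence modular forms; see \cite{Ber}.

\begin{lemma}\label{invariant}
Let $\Phi/\cF$ be a finite Galois extension which is stable under $\SL_2(F_v)$ for every finite place $v$ where $B$ splits. Then $\Phi=\cF$.
\end{lemma}

\begin{proof}
The stabilizer of $\Phi$ is open and contains $\bG^D$, so it has finite index. Replacing $\Phi$ by the compositum of its translates, we may assume that it is stable under $\bG$.

By Chevalley's congruence theorem for the units of $F$, the curves $X_n$ are cofinal with the quotients of $\cH$ by the principal congruence subgroups $\Gamma(m)\subset B^1$. Thus $\Phi$ comes from a Galois cover of $\Gamma\backslash\cH$ with group $J=\Gal(\Phi/\cF)$, for some torsion-free $\Gamma=\Gamma(m_0)$. The preimage in $\cH$ of the branch locus is discrete and depends only on $\Phi$. It is stable under $B^1$, which is dense in $\SL_2(\R)$, so it is empty. The cover is therefore $\Gamma'\backslash\cH$, with $\Gamma/\Gamma'=J$.

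The stability of $\Phi$ means that every $B^1$-conjugate of $\Gamma'$ contains some $\Gamma'\cap\Gamma(m)$. These subgroups thus define a group topology on $B^1$. Its completion is an extension
\[
1\to J\to\cE\to\bG\to1
\]
in which $B^1$ is dense. Let $\cE_D$ and $\cE^D$ be the preimages of $\bG_D$ and $\bG^D$. Let $Z$ be the centralizer of $J$ in $\cE^D$, and let $N$ be the closure of $[Z,Z]$. The group $\bG^D$ is topologically perfect and has no proper open subgroup of finite index. Hence $Z$ and $N$ map onto $\bG^D$ with central kernel, and $N$ is topologically perfect. It is normal in $\cE$.

For $x\in\cE_D$, the map $u\mapsto[x,u]$ is a continuous homomorphism from $N$ to the central subgroup $J\cap N$, so it is trivial. As $\cE=\cE_DN$, the group $J\cap N$ is central in $\cE$.

The quotient $\cE/N$ is a profinite extension of $\bG_D$ by $J/(J\cap N)$ in which $B^1$ is dense. By (a), $J\subset N$. So $J$ is central in $\cE$. By (b), every character of $J$ extends to a continuous character of $\cE$. Such a character is trivial on $N$. Therefore $J=1$.
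\end{proof}

\begin{proposition}\label{indep}
Let $\Phi/\cF$ be a finite Galois extension. There are a finite set $\Sigma$ of finite places where $B$ splits and a diagonal element $\gamma\in\prod_{v\in\Sigma}\SL_2(F_v)$ such that the fields $\gamma^i\Phi$, $i\geq0$, are linearly disjoint over $\cF$.
\end{proposition}

\begin{proof}
Let $\Phi_1,\dots,\Phi_b$ be the non-trivial Galois subextensions of $\Phi/\cF$. An open subgroup of $\SL_2(F_v)$ which contains all upper unipotent matrices also contains an antidiagonal matrix, so it is the whole group. By Lemma \ref{invariant}, for each $j$ there are therefore a place $v_j$ and an upper unipotent $u_j\in\SL_2(F_{v_j})$ with $u_j\Phi_j\neq\Phi_j$. Let $\Sigma=\{v_1,\dots,v_b\}$.

Descend $\Phi$ to a $G$-cover of some $X_n$. Every element of $W=\bG\cap U_n$ then lifts to an automorphism of $\Phi$ which commutes with $\Gal(\Phi/\cF)$. Take $\gamma_v=\diag(\varpi_v^a,\varpi_v^{-a})$ for $v\in\Sigma$, where $\varpi_v$ is a uniformizer and $a$ is so large that $\gamma^iu_j\gamma^{-i}\in W$ for all $i\geq1$ and all $j$.

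Suppose that $\Phi,\dots,\gamma^{m-1}\Phi$ are linearly disjoint, with compositum $\Psi$, and that $\Psi\cap\gamma^m\Phi\neq\cF$. This intersection is $\gamma^m\Phi_j$ for some $j$. The element $w=\gamma^mu_j\gamma^{-m}$ lies in $\gamma^iW\gamma^{-i}$ for $0\leq i<m$. It lifts to each $\gamma^i\Phi$ so as to commute with the Galois group, and hence it lifts in the same way to their tensor product $\Psi$. So $w$ preserves every Galois subextension of $\Psi/\cF$. This gives $u_j\Phi_j=\Phi_j$, a contradiction.
\end{proof}

\section{Ordinary specialization and auxiliary points}\label{secOrd}

The following form of Deuring's lifting theorem is classical. We derive it from the congruence relation.

\begin{lemma}\label{lift}
Let $n\geq3$. Let $\fq$ be a sufficiently large prime of $F$ which splits completely in $F_n$, and fix a place of $\Qb$ above it. Every non-cuspidal point of $X_n$ over $\cO_F/\fq$ is the specialization of a Heegner point which is fixed by the decomposition group, and $\fq$ splits in the CM field of this point.
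\end{lemma}

\begin{proof}
The curve has good reduction at $\fq$ and the diamond operator at $\fq$ is trivial. So the Hecke correspondence $T_\fq$ reduces to the sum of the graph of Frobenius and its transpose \cite[\S10]{Car}. The intersection of $T_\fq$ with the diagonal therefore specializes to twice the sum of the rational points.

Let $[z,g]$ be a non-cuspidal point of this intersection. The branches of $T_\fq$ through it correspond to the cosets $g^{-1}bgU_n$ contained in $U_n\diag(\varpi_\fq,1)U_n$, where $b\in B^\times$ fixes $z$. Such a $b$ is not central, because its norm generates $\fq$. So $[z,g]$ is a Heegner point with $K=F(b)$. The conjugate $\bar b$ also defines a branch. If it were the same branch, $\bar b/b$ would be a root of unity congruent to $1$ modulo $n$, hence equal to $1$. So the point has multiplicity at least two. It follows that exactly one point of the intersection lies above each non-cuspidal rational point, and it is fixed by the decomposition group.

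Finally, $\Tr(b)\equiv2\bmod n$, so $\Tr(b)\neq0$. All conjugates of $\Tr(b)^2/\Nrd(b)$ lie in $(0,4]$. This element would belong to $\fq$ if $\Tr(b)$ did, which is impossible for $\N\fq>4^{[F:\Q]}$. Hence the characteristic polynomial of $b$ has two distinct roots modulo $\fq$.
\end{proof}

For the rest of this section, $(Y,n,k)$ is a $G$-cover and $M/F$ is a finite Galois extension containing $k$.

\begin{proposition}\label{orbit}
Let $s\geq1$. There are a Heegner point $y\in X_n$ with CM field $K$, not a branch point, and an element $\sigma\in\cG_{MF^{(2)}}$ such that:
\begin{itemize}
\item[(i)] $c\sigma c=\sigma^{-1}$ on $K^{\rm ab}$;
\item[(ii)] the homomorphism $\cG_E\to G^s$ given by the fibres over $y,\sigma y,\dots,\sigma^{s-1}y$ is surjective, where $E=MK(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Proposition \ref{indep} to $\Phi=\cF\,\Qb(Y)$, obtaining $\Sigma$ and $\gamma_0$. Put $\gamma=\gamma_0^{[M:F]}$ and $m=s|G|^s$. For a suitable multiple $n_1$ of $n$, the maps
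\[
\pi_i:X_{n_1}\to X_n,\qquad [z,g]\mapsto[z,g\gamma^i],\qquad 0\leq i<m,
\]
are defined. The fibre product $Y_1$ of the covers $\pi_i^*Y$ gives a $G^m$-cover of $X_{n_1}$.

Choose a diagonal $\eta\in U_{n_1}\cap\prod_{v\in\Sigma}\SL_2(F_v)$ which is non-scalar at each $v\in\Sigma$. By Hensel's lemma there is a multiple $n_2$ of $n_1$ such that every element of $\eta U_{n_2}$ is conjugate under $U_{n_1}$ to an element which is diagonal and non-scalar at each $v\in\Sigma$. Choose also $\mathbf g\in G^m$ whose consecutive blocks of length $s$ run through $G^s$.

The curve $Y_1\times_{X_{n_1}}X_{n_2}$ is irreducible and Galois over $X_{n_1}$. Let $\fq$ be a large prime which splits completely in $MF_{n_2}$. By Chebotarev's theorem for curves over finite fields, $X_{n_1}$ has a point over $\cO_F/\fq$, neither a cusp nor a branch point, with Frobenius class $(\mathbf g,\eta)$. Lift it to a Heegner point $x$ by Lemma \ref{lift}. Let $K$ be its CM field and let $\Fr\in\cG_{MK}$ be a Frobenius element at the chosen place.

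Some point $[z,g]\in X_{n_2}$ above $x$ satisfies $\Fr[z,g]=[z,g\eta]$. By \eqref{rec}, the torus $g^{-1}\widehat K^\times g$ meets $\eta U_{n_2}$. After multiplying $g$ by an element of $U_{n_1}$, which does not change $x$, we may assume that $g_v^{-1}K_vg_v$ is the diagonal algebra for all $v\in\Sigma$. Then $t=g\gamma_0g^{-1}$ lies in $\widehat K^\times$ and $t\bar t=1$.

Let $\sigma_0\in\cG_K$ lift $\rec(t)$, and put $\sigma=\sigma_0^{[M:F]}$. It fixes $M$. Since $t\bar t=1$, it fixes $F^{\rm ab}$ and satisfies (i). With $y=\pi_0(x)$, equation \eqref{rec} gives
\[
\pi_i(x)=\sigma^iy,\qquad 0\leq i<m.
\]
The field $E$ is abelian over $MK$ and is fixed by $\Fr$. Under the homomorphism in (ii), the element $\sigma^{-js}\,\Fr\,\sigma^{js}\in\cG_E$ maps to a conjugate of the $j$-th block of $\mathbf g$. Jordan's lemma concludes the proof.
\end{proof}

\begin{proposition}\label{aux}
There is a Heegner point $y_0\in X_n$, not a branch point, such that for every $h\in G$ there is $\tau\in\cG_F$ with
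\[
\tau=c\ \text{ on }\Omega_M,\qquad \rho_{y_0}(\tau^2)=h.
\]
\end{proposition}

\begin{proof}
Write $\Omega=\Omega_M$; it is Galois over $F$. Let $b$ be the number of normal subgroups of $G$, and put $s=2b^2+1$ and $e=s|G|$. Apply Proposition \ref{orbit} with $e+s$ in place of $s$. Let $L_i=\sigma^iL_0$ be the field generated over $\Omega$ by the fibre over $\sigma^iy$.

We first show that $L_0,\dots,L_{s-1}$ are linearly disjoint over $\Omega$, each with group $G$. Let $\Lambda$ be the field generated over $E$ by these $s$ fibres. Then $\Gal(\Lambda/E)=G^s$ and $\Lambda\cap\sigma^e\Lambda=E$. Put $\Lambda'=\Lambda\cap\Omega$. The restriction of $\sigma$ lies in the abelian normal subgroup $\Gal(\Omega/MF^{(2)})$ of $\Gal(\Omega/MK)$. Hence, for $\nu\in\Gal(\Omega/E)$,
\[
\nu^{-1}\sigma^e\nu\sigma^{-e}=(\nu^{-1}\sigma\nu\sigma^{-1})^e .
\]
The right side is the $e$-th power of an element of $\Gal(\Omega/E)$, so it is trivial on $\Lambda'$. Therefore $\sigma^e$ normalizes $\Gal(\Omega/\Lambda')$. This gives $\Lambda'=\sigma^e\Lambda'\subset\Lambda\cap\sigma^e\Lambda=E$, as required.

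Next we show that $L_i\cap cL_i=\Omega$ for some $0\leq i\leq b^2$. Otherwise, for each such $i$ there are non-trivial Galois subextensions $N,N'$ of $L_0/\Omega$ with $\sigma^iN=c\sigma^iN'$. Two indices $i<j$ give the same pair. Then $\sigma^{-i}(c\sigma^{i-j}c)\sigma^j$ preserves $N$. By Proposition \ref{orbit}(i), this element agrees with $\sigma^{2(j-i)}$ on $E$. The group $\cG_E$ preserves $N$, which is the compositum of $\Omega$ with a Galois extension of $E$. So $N=\sigma^{2(j-i)}N\subset L_0\cap L_{2(j-i)}$, contrary to the previous paragraph.

Take such an $i$ and put $y_0=\sigma^iy$. Given $h$, there is $u\in\cG_\Omega$ which is trivial on $cL_i$ and satisfies $\rho_{y_0}(u)=h$. Put $\tau=cu$. Then $\tau^2=(cuc)u$, and $cuc$ is trivial on $L_i$.
\end{proof}

\section{Supersingular specialization of Heegner points}\label{secSS}

Fix $n\geq3$. Let $y\in X_n$ be a Heegner point with CM field $K$ and put $\Delta=\Delta(y)$. Let $\fp$ be a prime of $F$ which is inert in $K$, does not divide $n\Delta$, and at which $B$ splits. Fix a place $\fP$ of $\Qb$ above $\fp$ and a Frobenius element $\Fr\in\cG_F$ at $\fP$.

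\begin{lemma}\label{square}
If $\Fr=c$ on $F_n$, then $\Fr^2$ is trivial on $K(y)$.
\end{lemma}

\begin{proof}
The prime $\fp\cO_K$ is unramified in $K(y)$, so $\Fr^2$ acts on $y$ through the central id\`ele $\varpi_\fp^{\pm1}$. By hypothesis this id\`ele lies in $F^\times(\widehat F^\times\cap U_n)$, which acts trivially on $\Sh_n$.
\end{proof}

Let $B'$ be the totally definite quaternion algebra obtained from $B$ by changing the invariants at $\fp$ and at the split real place. We recall the description of the supersingular points from \cite[\S11]{Car} and \cite[\S3]{CV}. There is an embedding $K\subset B'$, and an identification of $\widehat B$ with $\widehat{B'}$ away from $\fp$ which is compatible with $K$, such that the following holds. The supersingular points of $\Sh_n$ modulo $\fP$ form the set
\[
\mathcal S=B'^\times\backslash\widehat{B'}^\times/U',\qquad U'=U_n^{\fp}\times\cO_{B'_\fp}^\times,
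\]
and the reduced norm to $F_+^\times\backslash\widehat F^\times/\Nrd(U')$ gives their distribution among the connected components. Heegner points whose CM field is inert at $\fp$ specialize to $\mathcal S$. If $y=[z,g]$, then $\rec(t)y$ specializes to $[tg']$, where $g'$ agrees with $g$ away from $\fp$.

The next result is of the type proved by Michel \cite{Mic}; the treatment of the conductor follows Clozel and Ullmo \cite{CU}. We give the proof because we need uniformity in $\fp$, in the order and in the subgroup at once.

\begin{proposition}\label{surj}
There is $\delta_0=\delta_0(F)>0$ such that the following holds when $\Delta$ is large in terms of $B$ and $n$. Suppose that $\N\fp\leq\Delta^{\delta_0}$. Let $H\subset\cG_{KF_n}$ be a subgroup whose image in $\Gal(K(y)/K)$ has index at most $\Delta^{\delta_0}$. Then every supersingular point of $X_n$ modulo $\fP$ is the specialization of $\sigma y$ for some $\sigma\in H$.
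\end{proposition}

\begin{proof}
Give $\mathcal S$ the probability measure induced by Haar measure. By the mass formula, $\#\mathcal S\ll\N\fp$ and each point has measure $\gg\N\fp^{-1}$. For a function $f$ on $\mathcal S$ and a character $\chi$ of $\Gal(K(y)/K)$, let $P_\chi(f)$ be the average of $f(tg')\chi(t)$ over this group. The average of $f$ on the specialization of $Hy$ is $\sum_\chi P_\chi(f)$, where $\chi$ runs over the characters trivial on $H$.

Let $f$ be the characteristic function of a supersingular point of $X_n$. Let $f_0$ be its orthogonal projection to the functions which factor through the reduced norm. On $X_n$ the function $f_0$ is a constant $\gg\N\fp^{-1}$, and $Hy\subset X_n$. The difference $f-f_0$ is a combination, with coefficients at most $1$ in absolute value, of $O(\N\fp)$ unit vectors $\varphi=\otimes\varphi_v$. Each lies in an infinite-dimensional automorphic representation of $B'^\times$. It therefore suffices to prove that
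\begin{equation}\label{period}
|P_\chi(\varphi)|^2\ll\N\fp^{a}\,\Delta^{-\kappa}
\end{equation}
for constants $a,\kappa>0$ depending only on $F$.

Let $\pi$ be the Jacquet--Langlands transfer of the representation generated by $\varphi$. It has parallel weight two and conductor $O(\N\fp)$, and it is tempered \cite{Bla}. The period vanishes unless $\chi$ is inverse to the central character on $\widehat F^\times$. In that case Waldspurger's formula (\cite{Wal}, \cite[Theorem 1.4]{YZZ}) gives
\[
|P_\chi(\varphi)|^2\ll
\frac{|L(\frac12,\pi\otimes\theta_\chi)|}{(\N\mathfrak d_{K/F})^{1/2}\,L(1,\eta_K)^2\,L(1,\pi,\mathrm{ad})}\prod_{v\nmid\infty}|\alpha_v| .
\]
Here $\theta_\chi$ is the automorphic induction of $\chi$ and $\eta_K$ is the quadratic character of $K/F$. The factor $\alpha_v$ equals $1$ unless $v$ divides $n\fp\Delta$ or the discriminants of $B$ and $F$. At the other places it is a bounded ratio of local $L$-factors times
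\[
I_v=\int_{K_v^\times/F_v^\times}\langle (g_v'^{-1}tg_v')\varphi_v,\varphi_v\rangle\,\chi_v(t)\,dt,
\]
where the image of $\cO_{K,v}^\times$ has measure one.

If $B'_v$ is a division algebra, then $|I_v|\leq2$. Otherwise let $q=\N v$ and $r=\mathrm{ord}_v\ff$. Let $x$ be the translate by $g'_v$ of the standard vertex of the Bruhat--Tits tree. If $t$ moves $x$ by a distance $d$, the matrix coefficient is $O((1+d)q^{-d/2})$ by \cite{CHH}. For $0\leq j\leq r$, the units of $K_v$ which move $x$ by at most $2j$ are the units of the order of conductor $\varpi_v^{r-j}$. They have measure $O(q^{j-r})$. The other cosets of $F_v^\times\cO_{K,v}^\times$ move $x$ by $2r+i$ with $i\geq1$, and there are at most two for each $i$. Hence $I_v\ll(1+r)^2q^{-r}$, and $\prod|\alpha_v|\ll_\varepsilon\Delta^\varepsilon\,\N\ff^{-1}$.

We have $L(1,\eta_K)\gg_\varepsilon\Delta^{-\varepsilon}$ by Brauer--Siegel, and $L(1,\pi,\mathrm{ad})\gg\N\fp^{-O(1)}$ by \cite{Bru}. Finally, Michel and Venkatesh \cite[Theorem 1.2]{MV} prove that
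\[
L(\tfrac12,\pi\otimes\theta_\chi)\ll C(\pi)^{O(1)}\,C(\theta_\chi)^{1/2-\kappa'}
\]
for an absolute $\kappa'>0$, where $C$ denotes the analytic conductor. The conductor of $\chi$ divides $n\ff$, so $C(\theta_\chi)\ll\Delta$. Since $(\N\mathfrak d_{K/F})^{1/2}\N\ff=\Delta^{1/2}$, we obtain \eqref{period}.
\end{proof}

It remains to find suitable primes. We use the following theorem of Cureton and Thorner \cite{CT}, sharpened by Liu \cite{Liu}: \emph{the Dedekind zeta function of every number field has no zero in $\mathrm{Re}(s)>31/32$}. For its consequences on Chebotarev's theorem see also \cite{FSW}.

\begin{lemma}\label{prime}
There is $a=a(F)$ with the following property. Let $L/F$ be a finite Galois extension with absolute discriminant $d_L$, let $\tau\in\Gal(L/F)$, and let $m\geq3$ be an integer. There is a prime $\fp\nmid m$ of $F$, unramified in $L$, whose Frobenius class contains $\tau$ and which satisfies $\N\fp\ll_F(\log|md_L|)^a$.
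\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of $\tau$. The explicit formula of Lagarias and Odlyzko \cite{LO} involves only zeros of $\zeta_L$. With $31/32$ in place of $1/2$ as the bound for their real parts, it gives
\[
\sum_{\N\fp\leq x,\ \Fr_\fp\in\mathcal C}\log\N\fp=\frac{|\mathcal C|}{[L:F]}\,x+O\Big(x^{31/32}\log x\,\big(\log|d_L|+[L:\Q]\log x\big)\Big).
\]
The primes dividing $m$ contribute $O(\log m)$, and $[L:\Q]\ll\log|3d_L|$ by Minkowski's bound. So the main term dominates when $x$ is a large constant times a large power of $\log|md_L|$.
\end{proof}

\section{Proof of the main theorem}\label{secProof}

We prove Theorem \ref{galois} with $\delta=\delta_0/2$. Let $(Y,n,k)$ be a $G$-cover.

\subsection*{Step 1: Choice of the auxiliary points}

Let $y_1\in X_n$ be any Heegner point which is not a branch point. Let $M/F$ be a finite Galois extension which contains $k$ and over which all points of the fibre over $y_1$ are rational. Let $y_0$ be the point given by Proposition \ref{aux}. Let $L/F$ be a finite Galois extension which contains $M$ and the CM fields of $y_0$ and $y_1$, and over which all points of the fibre over $y_0$ are rational.

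Choose $m\geq3$ divisible by $n$, $\Delta(y_0)$, $\Delta(y_1)$ and the primes ramified in $B$. We also require that the cover and the action of $G$ extend over $\cO_k[1/m]$, above the smooth model of $X_n$, and that the extended cover be \'etale along the closures of $y_0$ and $y_1$. These choices depend only on the cover.

\subsection*{Step 2: Choice of the prime}

Let $y\in X_n$ be a Heegner point with CM field $K$ and with $\Delta=\Delta(y)$ large. Let $k'/F$ be Galois of degree at most $\Delta^\delta$. Fix $h\in G$ and let $\tau$ be as in Proposition \ref{aux}.

We have $\log|d_{LK}|\ll\log\Delta$. By Lemma \ref{prime}, there are a prime $\fp\nmid m\Delta$ with $\N\fp\leq\Delta^{\delta_0}$, a place $\fP$ above it and a Frobenius element $\Fr$ at $\fP$ such that $\Fr=\tau$ on $LK$. Since $\tau=c$ on $\Omega_M$, the prime $\fp$ is inert in the CM fields of $y$, $y_0$ and $y_1$. Moreover $\Fr^2$ fixes $k$, $y_0$ and $y_1$, and
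\[
\rho_{y_0}(\Fr^2)=h,\qquad\rho_{y_1}(\Fr^2)=1 .
\]

\subsection*{Step 3: Comparison of the fibres}

Put $H=\cG_{k'kF^{(2)}}$. The extension $K(y)/F$ is unramified at the finite primes not dividing $n\Delta$, so $[K(y)\cap F^{(2)}:F]\ll_\varepsilon\Delta^\varepsilon$. The image of $H$ in $\Gal(K(y)/K)$ thus has index at most $\Delta^{\delta_0}$. By Proposition \ref{surj}, there are $\sigma_0,\sigma_1\in H$ with
\[
\sigma_0y\equiv y_0,\qquad\sigma_1y\equiv y_1\pmod\fP .
\]
By Lemma \ref{square}, $\Fr^2$ fixes $\sigma_0y$ and $\sigma_1y$. The cover is \'etale at the common specialization of $\sigma_iy$ and $y_i$. Reduction therefore identifies their fibres, compatibly with $G$ and with $\Fr^2$. Put $\nu_i=\sigma_i^{-1}\Fr^2\sigma_i$. Then $\rho_y(\nu_0)$ is conjugate to $h$, and $\rho_y(\nu_1)=1$.

The elements $\sigma_0$, $\sigma_1$ and $\Fr^2$ all fix $kF^{(2)}$, so they commute on $\Omega_k$. Also $\sigma_0$ and $\sigma_1$ fix $k'$. Hence $\nu_0\nu_1^{-1}$ lies in $\cG_{k'\Omega_k}$, and its image under $\rho_y$ is conjugate to $h$. As $h$ was arbitrary, Jordan's lemma gives $\rho_y(\cG_{k'\Omega_k})=G$. This proves Theorems \ref{galois} and \ref{main}. \qed

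\begin{remark}
If the CM field $K$ is fixed and only the conductor varies, the classical Chebotarev theorem for $LK/F$ provides the prime of Step 2. That case does not depend on \cite{CT,Liu}.
\end{remark}

\section{Families over Shimura curves}\label{secFam}

Let $V\subset X_n$ be a non-empty open set, defined over a number field $k\supset F_n$. Let $\rho:\pi_1(V)\to\GL_r(\Z_\ell)$ be a continuous representation of its arithmetic fundamental group. Write $N_\rho$ for the image of $\Gal(\overline\cF/\cF)$. It is the part of the geometric monodromy which remains on the whole congruence tower. We pass from finite covers to $\rho$ by Serre's Frattini argument \cite[\S10.6]{Ser2}.

\begin{theorem}\label{open}
For all but finitely many Heegner points $y\in V$, the image of $\cG_{\Omega_k}$ under the specialization of $\rho$ at $y$ contains $N_\rho$.
\end{theorem}

\begin{proof}
Let $\Pi$ be the image under $\rho$ of the absolute Galois group of $\bigcup_m\Omega_k(X_m)$. It contains $N_\rho$ as a normal subgroup. The points above $y$ in the tower $(X_m)$ are rational over $\Omega_k$. So the image $\Pi_y$ of $\cG_{\Omega_k}$ lies in $\Pi$.

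The Frattini subgroup of the compact $\ell$-adic Lie group $\Pi$ is open. Let $\overline\Pi$ be the quotient by it, and let $G$ be the image of $N_\rho$ in $\overline\Pi$. The group $\overline\Pi/G$ corresponds to an extension of the constant field $\Omega_k$, so $\Pi_y$ maps onto it. The group $G$ corresponds to a finite Galois extension of $\cF$, which descends to a $G$-cover over a larger number field. By Theorem \ref{galois}, the image of $\Pi_y$ in $\overline\Pi$ contains $G$ for all but finitely many $y$. For these $y$ the group $\Pi_y$ maps onto $\overline\Pi$, so $\Pi_y=\Pi$.
\end{proof}

\begin{corollary}\label{abelian}
Let $\mathcal A\to V$ be a polarized abelian scheme of relative dimension $g\geq2$ whose geometric monodromy is Zariski dense in $\Sp_{2g}$. For all but finitely many Heegner points $y$, the $\ell$-adic Galois image of $\mathcal A_y$ contains a fixed open subgroup of $\Sp_{2g}(\Z_\ell)$. In particular $\mathrm{End}_{\Qb}(\mathcal A_y)=\Z$.
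\end{corollary}

\begin{proof}
The geometric $\ell$-adic monodromy group has Lie algebra $\mathfrak{sp}_{2g}$. Its quotient by $N_\rho$ is a quotient of $\Gal(\cF/\Qb(X_n))$, so the Lie algebra of that quotient has only factors of type $A_1$. As $\mathfrak{sp}_{2g}$ is simple of rank $g\geq2$, the group $N_\rho$ is open.
\end{proof}

\begin{example}
Let $f\in\Qb[x]$ be square-free of degree $2g\geq4$. The family $w^2=f(x)(x-t)$ has Zariski dense monodromy in $\Sp_{2g}$ (see \cite{Hal}). Let $t$ be any non-constant function on $X_0^D(N)$ defined over $\Qb$. Then the Jacobian of $w^2=f(x)(x-t(y))$ has endomorphism ring $\Z$ for all but finitely many Heegner points $y$.
\end{example}

\section{Divisibility of Heegner points}\label{secDiv}

Assume now that $F=\Q$. Let $A/\Q$ be an elliptic curve without CM and let $\psi:X_n\to A$ be a non-constant morphism over $\Qb$. This includes the parametrizations by $X_0(N)$ and $X_0^D(N)$, which are quotients of some $X_n$. The next result concerns infinitely many covers at once, and uses the uniformity of \S\ref{secSS}.

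\begin{theorem}\label{div}
Let $k$ be a number field. There is an integer $m_0\geq1$ such that, for all but finitely many Heegner points $y$ of $X_n$, every integer $m\geq1$ with $\psi(y)\in mA(\Omega_k)$ divides $m_0$.
\end{theorem}

\begin{proof}
We may assume that $n\geq3$, and that $k/\Q$ is Galois, contains $F_n$ and is a field of definition of $\psi$. Write $\Omega=\Omega_k$. The extension $\Omega/k$ is metabelian. By Serre's theorem \cite{Ser1}, the image of $\cG_\Omega$ in $\GL_2(\widehat\Z)$ contains an open subgroup of $\SL_2(\widehat\Z)$. So the torsion subgroup of $A(\Omega)$ is finite, and $\psi(y)$ has infinite order for all but finitely many Heegner points.

\medskip\noindent\emph{A fixed prime $\ell$.} Apply Theorem \ref{open} to the affine representation given by the $\ell$-power division points of $\psi$. Its geometric monodromy is an open group of translations in $T_\ell A$. The group $\Gal(\cF/\Qb(X_n))$ has finite abelianization, so $N_\rho\neq0$. Choose $e$ with $N_\rho\not\subset\ell^eT_\ell A$. Then $\psi(y)\notin\ell^eA(\Omega)$ for all but finitely many $y$.

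\medskip
It remains to find $\ell_0$ such that $\psi(y)\notin\ell A(\Omega)$ for all primes $\ell>\ell_0$ and all $y$ with $\Delta=\Delta(y)$ large, independently of $\ell$. Suppose that $\psi(y)=\ell Q$ with $Q\in A(\Omega)$. For $\ell_0$ large we have $A(\Omega)[\ell]=0$. So $Q$ is unique, and hence rational over $E=kK(y)$. Let $\theta>0$ be a small constant.

\medskip\noindent\emph{The range $\ell_0<\ell\leq\Delta^\theta$.} Fix a Heegner point $y_0$ such that $P=\psi(y_0)$ has infinite order. Fix a finite Galois extension $M/\Q$ which contains $k$ and the CM field of $y_0$, and over which $y_0$ is rational. For some sign $\epsilon$, the point $R=P+\epsilon\,cP$ has infinite order.

For $S\in A(M)$, let $\kappa_S:\cG_{M(A[\ell])}\to A[\ell]$ be the Kummer homomorphism. For $\ell_0$ large, $\kappa_R$ is surjective \cite{Rib}. Both eigenspaces of $c$ on $A[\ell]$ are non-zero. Choose $u$ such that $\kappa_R(u)$ has non-zero component in the $\epsilon$-eigenspace. Replacing $u$ by $u^2$, we may assume that it fixes $\Q^{(2)}$. Put $\tau=cu$. Then $\tau^2$ acts on $[\ell]^{-1}(P)$ as the translation by
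\[
\kappa_P(u)+c\,\kappa_{cP}(u).
\]
This has the same $\epsilon$-component as $\kappa_R(u)$. So $\tau^2$ has no fixed point on $[\ell]^{-1}(P)$.

Let $L$ be the Galois closure of $MK([\ell]^{-1}P)$ over $\Q$. Its degree is $\ell^{O(1)}$, and it is unramified outside $\ell\Delta$ and a fixed set of primes. Hence $\log|d_L|\ll\ell^{O(1)}\log\Delta$. If $\theta$ is small enough, Lemma \ref{prime} gives a prime $p\leq\Delta^{\delta_0}$ with a Frobenius element $\Fr$ equal to $\tau$ on $L$. We may require that $p\nmid n\ell\Delta$, that $B$ split at $p$, and that $X_n$, $A$ and $\psi$ have good reduction above $p$.

By Proposition \ref{surj}, $\sigma y\equiv y_0$ for some $\sigma\in\cG_{kK}$. Multiplication by $\ell$ is \'etale at $p$, so $\Fr^2$ has no fixed point on $[\ell]^{-1}(\psi(\sigma y))$. But $\sigma Q$ lies in this set and is rational over $E$, which $\Fr^2$ fixes by Lemma \ref{square}. This is a contradiction.

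\medskip\noindent\emph{The range $\ell>\Delta^\theta$.} We use the usual lower bound for heights over fields of small local degree (compare \cite{BP}). By Lemma \ref{prime}, there is a prime $p\nmid n\Delta$, larger than any prescribed constant and with $p\ll(\log\Delta)^{O(1)}$, whose Frobenius class in $kK$ is that of $c$. By Lemma \ref{square}, every place of $E$ above $p$ is unramified with residue field $\mathbb F_{p^2}$.

Put $r=\#A(\mathbb F_{p^2})\leq(p+1)^2$. The non-zero point $rQ$ reduces to zero at all these places. Its $x$-coordinate therefore has height at least $2\log p$. For $p$ large, the canonical height satisfies $\hat h(rQ)\geq1$, so
\[
\ell^2\leq(p+1)^4\,\hat h(\psi(y)).
\]
The abelian surface attached to $y$ is a product of two elliptic curves with CM by the order of discriminant $-\Delta$ \cite[\S2.2]{Mol2}. Their heights are $O_\varepsilon(\Delta^\varepsilon)$ \cite[\S4]{HP}. The comparison of the Faltings height with a Weil height on the moduli space gives $\hat h(\psi(y))\ll_\varepsilon\Delta^\varepsilon$. Taking $\varepsilon=\theta$ contradicts $\ell>\Delta^\theta$ for $\Delta$ large.
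\end{proof}

\end{document}
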